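\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathcal H}
\newcommand{\K}{\mathcal K}
\renewcommand{\P}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Linear damping of Alfv\'en waves in a plasma column\\ with an arbitrary two-dimensional profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

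\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional incompressible ideal MHD equations, linearized about a straight magnetic field and a sub-Alfv\'enic parallel flow that depend on both transverse variables. The two Alfv\'en speeds are $C^2$ functions, locally constant on the wall, with no symmetry and no restriction on their critical points. We prove that the total pressure of any finite-energy solution is square integrable in space and time. Next, we show that the spectrum is absolutely continuous, except on an explicit subspace of fields supported in the critical sets. Finally, we prove that the motion across the resonant surfaces is damped, and that every solution scatters to two waves polarized along them. The pressure estimate fails if $C^2$ is replaced by $C^{1,\theta}$, $\theta<1$.

\medskip\noindent\textit{Keywords:} Alfv\'en continuum, resonant absorption, Kato smoothness, asymptotic completeness.
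\end{abstract}

\section{Introduction}
In a perfectly conducting fluid, each magnetic field line carries Alfv\'en waves at its own speed. When this speed varies across the field, the spectrum contains intervals (the Alfv\'en continuum), and collective oscillations are expected to die out although the energy is conserved. This mechanism, called phase mixing or resonant absorption, is used to heat laboratory plasmas \cite{CH} and to explain the behaviour of coronal loops \cite{Ion,Ter}. Consider a straight column with density $\rho(x)$, velocity $U(x)e_z$ and magnetic field $b(x)e_z$, where $x=(x_1,x_2)$ ranges over the cross-section. In incompressible ideal magnetohydrodynamics (MHD), the perturbations $u,h,p$ of the velocity, the magnetic field and the total pressure satisfy
\begin{equation}\label{eq:mhd}
\begin{aligned}
&\rho(\partial_t+U\partial_z)u+\rho(u\cdot\nabla U)e_z-b\,\partial_zh-(h\cdot\nabla b)e_z+\nabla p=0,\\
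&(\partial_t+U\partial_z)h+(u\cdot\nabla b)e_z-b\,\partial_zu-(h\cdot\nabla U)e_z=0,\qquad \dv u=\dv h=0.
\end{aligned}
\end{equation}
A wave of phase speed $\lambda$ resonates on the surfaces $\{c_\pm=\lambda\}$, where
\[
c_\pm:=U\pm v,\qquad v:=b/\sqrt\rho .
\]
We ask whether every perturbation of finite energy is damped, and what remains of it as $t\to\infty$.

The question goes back to the formal analysis of Tataronis and Grossmann \cite{TG}. The damping theorems known to us concern planar motions about profiles that depend on one variable. They cover:
(a) a strictly monotone field without flow, by Ren and Zhao \cite{RZ};
(b) sub-Alfv\'enic flows whose speeds $c_\pm$ have non-degenerate critical points, by Liu, Masmoudi, Zhai and Zhao \cite{LMZZ};
(c) monotone profiles with a neutral line \cite{ZZZ,RWZ};
(d) a slowly varying monotone shear in a constant field, for which Li \cite{Li} recently obtained sharp rates and asymptotic completeness.
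The closest to our setting is (b). For two-dimensional profiles, Raikov \cite{Rai} located the essential spectrum of the compressible model, and numerical and formal studies \cite{Ter,RW} indicate that resonant absorption survives the loss of symmetry.

To our knowledge, three questions about \eqref{eq:mhd} have therefore remained open:
\begin{enumerate}
\item damping for profiles that depend on two variables;
\item the spectral type of the Alfv\'en continuum for such profiles, in particular when the critical points are degenerate or not isolated;
\item the long-time behaviour of all finite-energy solutions in this setting.
\end{enumerate}
We answer them for all sub-Alfv\'enic equilibria whose speeds $c_\pm$ are of class $C^2$ and locally constant on the wall. No spectral hypothesis is made. We do not obtain pointwise decay rates, and we do not treat compressibility or the regimes of (c) and (d).

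Our starting point is an idea of Kachanovska and Peillon \cite[Section 4.1]{KP}, who proved a limiting absorption principle for the hybrid resonance of a cold plasma. They bound the conormal trace on the resonant curve by the power absorbed in a layer whose width is the absorption parameter. Once this trace is known, the problem splits into two sign-definite ones. Their treatment of the latter uses elliptic regularity, and needs a coefficient that vanishes exactly to first order. We observe that for Alfv\'en waves the absorbed power controls the \emph{maximum} of the pressure on the resonant curves, with a constant that does not deteriorate near critical points. The two sign-definite problems can then be handled by truncation.

Section \ref{sec:setting} describes the problem and states the results. Section \ref{sec:key} contains the key estimate and its spectral consequences. Section \ref{sec:refined} refines this estimate away from the critical values, which allows us to study the long-time limit in Section \ref{sec:scat}. In Section \ref{sec:sharp} we examine less regular profiles.

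\section{The problem, notation, principal results}\label{sec:setting}
\subsection{The problem in a column}
\subsubsection{The geometry and the equilibrium}
Let $\Omega$ be a connected open subset of the flat torus $(\R/\ell\Z)^2$, with smooth, possibly empty, boundary. This includes bounded plane domains, periodic channels and the torus itself. The column is $Q=\Omega\times\R/2\pi\Z$.

\begin{assumption}\label{ass}
\leavevmode
\begin{itemize}
\item $\rho,b\in C^1(\overline\Omega)$ are positive, and $c_\pm\in C^2(\overline\Omega)$.
\item $c_-<0<c_+$ in $\overline\Omega$.
\item $c_+$ and $c_-$ are constant on each connected component of $\partial\Omega$.
\end{itemize}
\end{assumption}
The second item is Stern's condition $\rho U^2<b^2$, as in \cite{LMZZ}. It holds for every static equilibrium.

The averages in $z$ decouple in \eqref{eq:mhd} and carry no Alfv\'en waves. By a \emph{finite-energy solution} we thus mean a solution $(u,h)\in C(\R;L^2(Q)^6)$, tangent to the wall, such that $u,h,p$ have zero average in $z$.

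\subsubsection{Notation}
\paragraph{Differential operators.} For functions of $x$ we identify $\nabla c$ with $(\partial_1c,\partial_2c,0)$ and set $\nabla^\perp c=(-\partial_2c,\partial_1c,0)$. For a vector field $X$ we set $X_\perp=(X_1,X_2)$ and $\curl X=\partial_1X_2-\partial_2X_1$. On the Fourier mode $e^{ikz}$, $k\in\Z\setminus\{0\}$, we use $\nabla_k=(\partial_1,\partial_2,ik)$ and $\dv_k=\nabla_k\cdot{}$. The dot product is bilinear, and $\|\cdot\|$ is the $L^2$-norm. The solenoidal fields tangent to the wall form the space
\[
\mathcal S_k:=\Big\{Y\in L^2(\Omega)^3:\ \int_\Omega Y\cdot\overline{\nabla_k\phi}=0\ \text{ for all }\phi\in H^1(\Omega)\Big\}.
\]

\paragraph{Unknowns.} We replace $(u,h)$ by the derivatives $Y=\partial_z\xi$, $V=\partial_t\xi$ of the Lagrangian displacement $\xi$, cf.\ \cite{FR}. They are defined by
\begin{equation}\label{eq:YV}
h=bY-(\partial_z^{-1}Y\cdot\nabla b)e_z,\qquad u=V+UY-(\partial_z^{-1}Y\cdot\nabla U)e_z .
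\end{equation}
To $\Psi=(Y,V)$ we associate
\[
Z_\pm:=V+c_\mp Y,\qquad\text{so that}\quad Z_--Z_+=2vY .
\]
The transverse parts of $Z_\pm$ are the Els\"asser variables $u_\perp\mp h_\perp/\sqrt\rho$.

\paragraph{Energy spaces.} Let $\K$ be $L^2(\Omega)^6$ with the norm
\[
\|\Psi\|_\K^2:=\int_\Omega\rho\,\big(|V|^2-c_+c_-|Y|^2\big)=\sum_\pm\int_\Omega\frac{\rho|c_\pm|}{2v}|Z_\pm|^2 .
\]
The operator $M(Y,V):=(-V,\,2UV+c_+c_-Y)$ multiplies $Z_\pm$ by $c_\pm$, hence it is self-adjoint in $\K$. We set $\H_k:=\mathcal S_k\times\mathcal S_k$, and denote by $\P$ the orthogonal projector of $\K$ onto $\H_k$.

\subsubsection{A preliminary well-posedness result}
\begin{lemma}\label{lem:wp}
The operator $T=T_k:=\P M$ is bounded and self-adjoint in $\H_k$. There is a compact operator $G:\H_k\to H^1(\Omega)$, bounded into $H^2_{loc}(\Omega)$, such that $q=G\Psi$ satisfies
\begin{gather}
T\Psi=M\Psi+(0,\rho^{-1}\nabla_kq),\label{eq:T}\\
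\int_\Omega\rho^{-1}\nabla_kq\cdot\overline{\nabla_k\phi}=\int_\Omega(\nabla c_+\cdot Z_++\nabla c_-\cdot Z_-)\,\overline\phi\qquad\forall\phi\in H^1(\Omega),\label{eq:q}
\end{gather}
and $|k|\,\|\nabla_kq\|\le C\|\Psi\|_\K$, with $C$ independent of $k$. The finite-energy solutions are given, mode by mode, by
\[
\Psi_k(t)=e^{-iktT_k}\Psi_k(0),\qquad p_k(t)=ik\,G\Psi_k(t).
\]
The conserved quantity $\sum_k\|\Psi_k\|_\K^2$ is equivalent to $\|u\|^2+\|h\|^2$.
\end{lemma}
\begin{proof} See Appendix \ref{app}. \end{proof}

The change $(U,V)\to(-U,-V)$ replaces $c_\pm$ by $-c_\mp$ and $T$ by $-T$. We will use this symmetry to consider nonnegative spectral values only.

\subsection{Principal results}
Assumption \ref{ass} is in force throughout.

\begin{theorem}[Integrated decay of the pressure]\label{thm:A}
Every finite-energy solution satisfies
\begin{equation}\label{eq:A}
\int_\R\|p(t)\|^2_{L^2(Q)}\,dt\le C\big(\|u(0)\|^2_{L^2(Q)}+\|h(0)\|^2_{L^2(Q)}\big).
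\end{equation}
The constant depends only on $\Omega$ and on upper bounds for $\|c_\pm\|_{C^2}$, $\|b\|_{C^1}$, $\rho$, $1/\rho$ and $1/|c_\pm|$.
\end{theorem}

The next result determines the singular subspace of $T_k$, that is, the sum of its pure point and singular continuous subspaces.

\begin{theorem}[Nature of the Alfv\'en continuum]\label{thm:B}
For each $k\neq0$, the singular subspace of $T_k$ equals
\[
\H_k^0:=\{\Psi\in\H_k:\ Z_\pm=0\ \text{a.e.\ on }\{\nabla c_\pm\neq0\}\}.
\]
On this subspace $G=0$ and $T_k=M$. In particular, if the critical sets $\{\nabla c_\pm=0\}$ have zero area, the spectrum of $T_k$ is purely absolutely continuous.
\end{theorem}

\begin{remark}
Both kinds of singular spectrum occur. If $c_+$ is constant on an open set, this constant is an eigenvalue of infinite multiplicity. In a periodic channel, take $\rho=1$, $U=0$ and a smooth, strictly increasing $b(x_1)$ whose derivative vanishes on a Cantor set $A$ of positive measure. Then $(\one_A(x_1)e_2,0)\in\H_k^0$, and its spectral measure has no atoms.
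\end{remark}

\begin{theorem}[Damping and asymptotic completeness]\label{thm:C}
For every finite-energy solution there is a unique pair $\zeta_\pm\in L^2(Q)^3$ such that, as $t\to+\infty$,
\[
\big\|Z_\pm(t,x,z)-\zeta_\pm(x,z-c_\pm(x)t)\big\|_{L^2(Q)}\to0 .
\]
It satisfies $\nabla c_\pm\cdot\zeta_\pm=0$. Moreover,
\begin{equation}\label{eq:damp}
\big\|\nabla c_\pm\cdot(u\mp h/\sqrt\rho)(t)\big\|_{L^2(Q)}\to0,\qquad \|\nabla p(t)\|_{L^2(Q)}\to0 .
\end{equation}
Conversely, let $\zeta_\pm\in L^2(Q)^3$ have zero average in $z$, satisfy $\nabla c_\pm\cdot\zeta_\pm=0$, and vanish on $\{\nabla c_\pm=0\}$. Then this pair arises from exactly one finite-energy solution.
\end{theorem}
For a static equilibrium, \eqref{eq:damp} says that both $u\cdot\nabla v$ and $h\cdot\nabla v$ tend to zero. The last result concerns the regularity of the profile.

\begin{proposition}\label{prop:sharp}
Let $0<\theta<1$, let $\Omega$ be the unit disc, $\rho=1$ and $U=0$. There is a family of smooth radial functions $b\ge1/2$, bounded in $C^{1,\theta}(\overline\Omega)$, along which the best constant in \eqref{eq:A} tends to infinity.
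\end{proposition}

\subsection{A road-map to the proofs}
We rely on Kato's theory of smooth operators, in the following form.

\begin{theorem}[{\cite{Kato}, \cite[Theorems XIII.23, XIII.25]{RS}}]\label{thm:kato}
Let $T$ be self-adjoint and let $B$ be a bounded operator into another Hilbert space. Assume that $\|B\one_I(T)\|^2\le\beta|I|$ for all bounded intervals $I$. Then
\[
\int_\R\|Be^{-isT}\Psi\|^2ds\le2\pi\beta\|\Psi\|^2,
\]
and $\Ran B^*$ is contained in the absolutely continuous subspace of $T$.
\end{theorem}

We are thus led to study states whose spectrum lies in $[\lambda-\nu,\lambda+\nu]$. The half-width $\nu$ plays the role of the absorption in \cite{KP}, and $\nu\|\Psi\|_\K^2$ that of the absorbed power. First we bound the pressure of such states uniformly in $\lambda$, which gives Theorems \ref{thm:A} and \ref{thm:B}. Thanks to the latter, we may then discard the critical values, and gain derivatives along the resonant curves. This yields the convergence of the tangential part of $Z_\pm$ and the decay of its normal part.

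\section{The key estimate. Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:key}
\subsection{A bound that is uniform near critical points}
\begin{theorem}\label{thm:key}
Let $L\ge1$. Let $a\in C^2(\overline\Omega)$ be real and constant on each component of $\partial\Omega$, with $|a|,|\nabla a|,|\nabla^2a|\le L$. Let $w$ be measurable, with $L^{-1}\le w\le L$. Then, for all $k\neq0$, $0<\nu\le1$, $Y\in\mathcal S_k$ and $q\in H^1(\Omega)$,
\begin{equation}\label{eq:key}
|k|\,\|q\|^2\le C(\Omega,L)\big(\nu\|Y\|^2+\nu^{-1}\|waY-\nabla_kq\|^2\big).
\end{equation}
\end{theorem}

\begin{remark}
For $k=0$ and $Y=\nabla^\perp\psi$, the relation $waY=\nabla q$ gives $\dv(wa\nabla\psi)=0$, which is an equation of the type studied in \cite{KP}. The conormal trace of $\psi$ is then the tangential derivative of $q$.
\end{remark}

In this subsection, $\lesssim$ hides constants that depend on $\Omega$ and $L$ only. We call $t\in\R$ \emph{admissible} if it is neither a critical value nor a boundary value of $a$. By Sard's theorem, which applies to $C^2$ functions of two variables, almost every $t$ is admissible. The proof of Theorem \ref{thm:key} uses the following trace inequality.

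\begin{lemma}\label{lem:trace}
For every admissible $t$ and every $q\in C^1(\overline\Omega)$,
\[
|q(x)|^2\lesssim\frac1{|k|}\int_{\{a=t\}}\frac{|\nabla_kq|^2}{|\nabla a|}\qquad\text{for all }x\in\{a=t\}.
\]
\end{lemma}
\begin{proof}
Each component $\gamma$ of $\{a=t\}$ is a periodic orbit of $\dot x=\nabla^\perp a(x)$. The measure $|\nabla a|^{-1}\times$(arc length) on $\gamma$ is the time $ds$ of this flow.

The period $\tau$ is bounded from below, as in Yorke's theorem \cite{Yor}. Indeed, $|\ddot x|\le L|\dot x|$, hence $|\dot x(s)-\dot x(0)|\le(e^{Ls}-1)|\dot x(0)|$. If $L\tau\le\log2$, then $\dot x(s)\cdot\dot x(0)>0$ for $0\le s<\tau$. In this case $\int_0^\tau\dot x\,ds$ is a nonzero element of $(\ell\Z)^2$, so that $L\tau\ge\ell$. In all cases $\tau\ge\tau_0:=\min(\log2,\ell)/L$.

Since $|\frac{d}{ds}q(x(s))|\le L|\nabla q|$, we obtain
\[
\max_\gamma|q|^2\le\frac1{\tau_0}\int_0^\tau|q|^2ds+2L\int_0^\tau|q||\nabla q|\,ds\le\Big(\frac1{\tau_0k^2}+\frac L{|k|}\Big)\int_0^\tau|\nabla_kq|^2ds.\qedhere
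\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Both sides of \eqref{eq:key} are continuous in $q\in H^1(\Omega)$, so we may take $q\in C^1(\overline\Omega)$. Set
\[
f:=waY-\nabla_kq,\qquad D:=\nu\|Y\|^2+\nu^{-1}\|f\|^2 .
\]

\textbf{A bound in the resonant layer.} From $\nabla_kq=waY-f$ we get
\begin{equation}\label{eq:layer}
\int_{\{|a|<2\nu\}}|\nabla_kq|^2\le8L^2\nu^2\|Y\|^2+2\|f\|^2\lesssim\nu D .
\end{equation}
By the coarea formula, there are admissible levels $t_+\in(\nu,2\nu)$ and $t_-\in(-2\nu,-\nu)$ such that $\int_{\{a=t_\pm\}}|\nabla_kq|^2/|\nabla a|\lesssim D$. These level sets may be empty. Lemma \ref{lem:trace} provides $\mu\ge0$ with
\begin{equation}\label{eq:mu}
|q|\le\mu\ \text{ on }\{a=t_+\}\cup\{a=t_-\},\qquad\mu^2\lesssim D/|k| .
\end{equation}

\textbf{The two sign-definite problems.} Let $\Phi(\sigma):=(|\sigma|-\mu)_+\,\sigma/|\sigma|$ for $\sigma\in\mathbb C$, with $\Phi(0)=0$. Since $\Phi$ is the identity minus the projection onto a disc,
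\begin{equation}\label{eq:firm}
\Re\big[(\sigma-\sigma')\overline{(\Phi(\sigma)-\Phi(\sigma'))}\big]\ge|\Phi(\sigma)-\Phi(\sigma')|^2 .
\end{equation}
Define $\phi:=\Phi(q)$ in $O_+:=\{a>t_+\}$ and $\phi:=0$ elsewhere. By \eqref{eq:mu}, $\phi$ is Lipschitz. Applying \eqref{eq:firm} to difference quotients, and with $\sigma'=0$, we find $\Re(\nabla_kq\cdot\overline{\nabla_k\phi})\ge|\nabla_k\phi|^2$ a.e.\ in $O_+$. As $Y\in\mathcal S_k$,
\[
0=\int_\Omega Y\cdot\overline{\nabla_k\phi}=\int_{O_+}\frac{(\nabla_kq+f)\cdot\overline{\nabla_k\phi}}{wa}.
\]
We take the real part and use the Cauchy--Schwarz inequality:
\[
\frac{k^2}{L^2}\|\phi\|^2\le\int_{O_+}\frac{|\nabla_k\phi|^2}{wa}\le\int_{O_+}\frac{|f|^2}{wa}\le\frac L\nu\|f\|^2\le LD .
\]
Since $|q|\le\mu+|\phi|$ in $O_+$, this gives $\int_{O_+}|q|^2\lesssim D/|k|$. The same argument, with $|a|$ in place of $a$, applies in $O_-:=\{a<t_-\}$.

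\textbf{The final bound.} The rest of $\Omega$ lies in $\{|a|<2\nu\}$, where $k^2\int|q|^2\lesssim D$ by \eqref{eq:layer}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}
\begin{proof}[Proof of Theorem \ref{thm:A}]
We show that, with $G$ acting into $L^2(\Omega)$,
\begin{equation}\label{eq:GI}
\|G\one_I(T)\|^2\lesssim\nu/|k|,\qquad I=[\lambda-\nu,\lambda+\nu].
\end{equation}
For $\nu>1$ this follows from Lemma \ref{lem:wp}. Let $\nu\le1$. By symmetry, and because $\|T\|\le\|M\|$, we may assume $0\le\lambda\le\|M\|+1$.

Let $\Psi\in\Ran\one_I(T)$ and $q=G\Psi$. Denote by $F_\pm$ the components $Z_\pm$ of $(T-\lambda)\Psi$. By \eqref{eq:T},
\begin{equation}\label{eq:Z}
(c_\pm-\lambda)Z_\pm+\rho^{-1}\nabla_kq=F_\pm,\qquad\|F_\pm\|\lesssim\nu\|\Psi\|_\K .
\end{equation}
We multiply these equations by $c_\mp-\lambda$, subtract them, and use $Z_--Z_+=2vY$. This yields
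\begin{equation}\label{eq:Y}
waY=\nabla_kq+f,\qquad a:=c_+-\lambda,\quad w:=\rho(\lambda-c_-),\quad\|f\|\lesssim\nu\|\Psi\|_\K,
\end{equation}
where $f=\frac\rho{2v}[(c_--\lambda)F_+-(c_+-\lambda)F_-]$. Since $c_-<0\le\lambda$, the weight $w$ is bounded from below. Theorem \ref{thm:key} now gives \eqref{eq:GI}.

By Theorem \ref{thm:kato} and the change of variable $s=kt$,
\[
\int_\R\|p_k(t)\|^2dt=|k|\int_\R\|Ge^{-isT}\Psi_k(0)\|^2ds\lesssim\|\Psi_k(0)\|_\K^2 ,
\]
uniformly in $k$. We conclude by summing over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\H_s$ be the singular subspace. By \eqref{eq:GI} and Theorem \ref{thm:kato}, $\H_s\subset(\Ran G^*)^\perp=\ker G$. Hence $T=M$ on the invariant subspace $\H_s$, and the spectral projectors of $T$ and $M$ agree there. Given $\Psi\in\H_s$, there is thus a Borel set $\mathcal N\subset\R$ of measure zero with $\one_{\mathcal N}(M)\Psi=\Psi$. This means that $Z_\pm$ vanishes outside $c_\pm^{-1}(\mathcal N)$. By the coarea formula, $\nabla c_\pm=0$ a.e.\ on $c_\pm^{-1}(\mathcal N)$. Therefore $\Psi\in\H_k^0$.

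Conversely, if $\Psi\in\H_k^0$, then $G\Psi=0$ by \eqref{eq:q}, and $T\Psi=M\Psi\in\H_k^0$. The spectral measure of $\Psi$ is therefore carried by the critical values of $c_\pm$. These form a null set by Sard's theorem.
\end{proof}

\section{Refined estimates away from the critical values}\label{sec:refined}
From now on $k$ is fixed. Let $\mathcal C$ consist of $0$ and of the critical and boundary values of $c_\pm$. It is a closed null set. We fix a compact interval $J\subset(0,\infty)\setminus\mathcal C$ with $|J|\le1$, and write
\[
c:=c_+,\qquad\Sigma_J:=c^{-1}(J).
\]
The set $\Sigma_J$ is a compact subset of $\Omega$. Choose a real $\chi\in C_c^\infty(\Omega)$, equal to $1$ on an open neighbourhood $O$ of $\Sigma_J$, with $\nabla c\neq0$ on $\supp\chi$. Outside $O$, $|c-\lambda|$ is bounded from below uniformly in $\lambda\in J$. Hidden constants may now depend on $k$, $J$ and the equilibrium, but not on $\lambda$, $\nu$ or $\Psi$.

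\subsection{A weighted bound on second derivatives}
\begin{proposition}\label{prop:H2}
Let $I=[\lambda-\nu,\lambda+\nu]\subset J$, $\Psi\in\Ran\one_I(T)$, $q=G\Psi$ and $a=c-\lambda$. Then
\[
\|q\|_{H^1(\Omega)}^2+\int_\Omega|a|\,|\nabla^2(\chi q)|^2\lesssim D:=\nu\|\Psi\|_\K^2 .
\]
\end{proposition}
\begin{proof}
By \eqref{eq:GI}--\eqref{eq:Y}, $\|q\|^2\lesssim D$ and $\|f\|^2+\|F_\pm\|^2\lesssim\nu D$. Set $g:=\chi q\in H^2(\Omega)$ and $N:=\|\nabla g\|$.

\textbf{A bound away from the resonance.} We test $Y\in\mathcal S_k$ with $a^3q$ and use \eqref{eq:Y}:
\[
\int_\Omega\frac{a^2}w(\nabla_kq+f)\cdot\overline{\nabla_kq}+3\int_\Omega\frac aw\,\overline q\,(\nabla_kq+f)\cdot\nabla c=0 .
\]
Young's inequality gives $\|a\nabla_kq\|^2\lesssim D$. Consequently,
\begin{equation}\label{eq:away}
\|a\nabla g\|^2\lesssim D,\qquad\|q\|_{H^1}^2\lesssim N^2+D .
\end{equation}

\textbf{The equation for $g$.} Since $c_--\lambda$ does not vanish, \eqref{eq:Z} gives $\|Z_-\|^2\lesssim N^2+D$. Then \eqref{eq:q} yields $\Delta g=-\chi\rho\nabla c\cdot Z_++r_0$, with $\|r_0\|^2\lesssim N^2+D$. We multiply by $a$ and substitute $aZ_+=F_+-\rho^{-1}\nabla_kq$. The result is
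\begin{equation}\label{eq:g}
\nabla c\cdot\nabla g=a\Delta g+ar+e,\qquad\|r\|^2\lesssim N^2+D,\quad\|e\|^2\lesssim\nu D,
\end{equation}
where $r=a^{-1}q\nabla c\cdot\nabla\chi-r_0$ and $e=\chi\rho\nabla c\cdot F_+$. By Lemma \ref{lem:wp}, we also have $\|\Delta g\|^2\lesssim\|\Psi\|_\K^2=D/\nu$.

\textbf{A Rellich multiplier.} Let $m:=(a^2+\nu^2)^{1/2}$. Then $\nabla m=(a/m)\nabla c$ and $|\nabla^2m|\lesssim1+\nu^2m^{-3}$. By \eqref{eq:Y},
\[
\nu^2m^{-3}|\nabla q|^2\lesssim\nu|Y|^2+\nu^{-1}|f|^2 .
\]
Since $m$ is bounded from below on $\supp\nabla\chi$, it follows that $\int|\nabla^2m||\nabla g|^2\lesssim N^2+D$. Integration by parts gives the two identities
\begin{align}
\Re\int_\Omega\Delta g\,\nabla m\cdot\nabla\overline g&=\int_\Omega\Big(\tfrac12\Delta m\,|\nabla g|^2-(\nabla^2m)\nabla g\cdot\nabla\overline g\Big),\label{eq:rel}\\
\int_\Omega m\big(|\nabla^2g|^2-|\Delta g|^2\big)&=\int_\Omega\Big(\Delta m\,|\nabla g|^2-(\nabla^2m)\nabla g\cdot\nabla\overline g\Big),\label{eq:boch}
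\end{align}
and both right-hand sides are $O(N^2+D)$. By \eqref{eq:g}, the left-hand side of \eqref{eq:rel} equals
\[
\int_\Omega\frac{a^2}m|\Delta g|^2+\Re\int_\Omega\frac{a^2}m\Delta g\,\overline r+\Re\int_\Omega\frac am\Delta g\,\overline e .
\]
The last term is bounded by $\|\Delta g\|\|e\|\lesssim D$, and the second one is handled by Young's inequality. Thus $\int(a^2/m)|\Delta g|^2\lesssim N^2+D$. As $m\le a^2/m+\nu$, the same bound holds for $\int m|\Delta g|^2$. With \eqref{eq:boch} we obtain
\begin{equation}\label{eq:mH2}
\int_\Omega m|\nabla^2g|^2\lesssim N^2+D .
\end{equation}

\textbf{A bound on $N$.} Let $A:=\int|a||\nabla g|^2$. By \eqref{eq:away}, $A\lesssim ND^{1/2}$. We expand the identity $\int\dv(a|\nabla g|^2\nabla c)=0$, and use \eqref{eq:mH2} and $\nabla c\ne0$ on $\supp\chi$:
\[
N^2\lesssim\int_\Omega|\nabla c|^2|\nabla g|^2\lesssim A+A^{1/2}(N^2+D)^{1/2}.
\]
Young's inequality gives $N^2\lesssim A+D$, and then $N^2\lesssim D$. The proposition follows from \eqref{eq:away} and \eqref{eq:mH2}.
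\end{proof}

\subsection{Smoothing along the resonant curves}
We cover $\Sigma_J$ by finitely many open subsets of $O$, on each of which $(\sigma,y)=(c(x),x_i)$, with $i=1$ or $2$, is a $C^2$ chart. Let $(\varphi_j)$ be smooth functions, compactly supported in these charts, whose sum is $1$ near $\Sigma_J$.

All charts are treated alike. We therefore drop $j$, take $y=x_2$, and set $\kappa:=\partial_1c\ne0$. Then $\nabla^\perp c\cdot\nabla=\kappa\partial_y$. Functions supported in the chart are regarded as functions of $(\sigma,y)\in\R^2$. A hat denotes the Fourier transform in $y$, with dual variable $\eta$, and $\Lambda$ is the multiplier $\langle\eta\rangle=(1+\eta^2)^{1/2}$. We define the bounded operators
\[
B_1\Psi:=\big(\Lambda^{1/2}\partial_\sigma(\varphi q),\ \Lambda^{3/2}(\varphi q)\big),\qquad B_2\Psi:=\Lambda^{-1/2}n,\qquad n:=\varphi\kappa^{-1}\nabla c\cdot Y .
\]

\begin{corollary}\label{cor:smooth}
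For $\Psi\in\Ran\one_J(T)$ and $\Psi(s):=e^{-isT}\Psi$,
\[
\int_\R\Big(\|G\Psi(s)\|^2_{H^1}+\|B_1\Psi(s)\|^2+\|B_2\Psi(s)\|^2\Big)ds\lesssim\|\Psi\|_\K^2 .
\]
\end{corollary}
\begin{proof}
We apply Theorem \ref{thm:kato} to the three operators composed with $\one_J(T)$. It suffices to prove $\|B_i\Psi\|^2\lesssim D$ in the setting of Proposition \ref{prop:H2}. In the chart, $a=\sigma-\lambda$.

\textbf{A bound on $B_1$.} Let $E\in H^1(\R^2)$ have compact support. We multiply $\int|\hat E|^2d\sigma=-2\Re\int a\,\partial_\sigma\hat E\,\overline{\hat E}\,d\sigma$ by $\langle\eta\rangle$ and integrate in $\eta$. This gives the embedding, cf.\ \cite{BG},
\[
\|\Lambda^{1/2}E\|^2\le\int_{\R^2}|a|\big(|E|^2+|\nabla E|^2\big).
\]
Suppose that $E$ is a linear combination of $q$ and its first derivatives, with coefficients that are bounded in $C^1$ and supported in $\supp\varphi$. Then Proposition \ref{prop:H2} gives
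\begin{equation}\label{eq:E}
\|\Lambda^{1/2}E\|^2\lesssim D .
\end{equation}
The choices $E=\varphi q$, $\partial_y(\varphi q)$ and $\partial_\sigma(\varphi q)$ yield $\|B_1\Psi\|^2\lesssim D$.

\textbf{A bound on $B_2$.} In the chart, $\dv_kY=0$ implies
\[
\partial_\sigma n=-\partial_y(\varphi\kappa^{-1}Y_2)+\kappa^{-1}(\nabla\varphi\cdot Y-ik\varphi Y_3).
\]
In particular, $\hat n(\cdot,\eta)\in H^1(\R)$ for a.e.\ $\eta$. We multiply by $a$, which commutes with $\partial_y$, and use \eqref{eq:Y}:
\[
a\,\partial_\sigma n=\partial_y(E_1+e_1)+E_2+e_2 ,
\]
where the $E_i$ satisfy \eqref{eq:E} and $\|e_i\|^2\lesssim\nu D$. Hardy's inequality in $\sigma$ then gives
\[
\|\hat n(\cdot,\eta)\|\le2\|a\,\partial_\sigma\hat n(\cdot,\eta)\|\lesssim\langle\eta\rangle\sum_i\big(\|\hat E_i(\cdot,\eta)\|+\|\hat e_i(\cdot,\eta)\|\big).
\]
Following \cite[Section 4.2]{KP}, we split the tangential frequencies at $1/\nu$. We use the last bound for $\langle\eta\rangle\le1/\nu$, and $\langle\eta\rangle^{-1}<\nu$ otherwise:
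\[
\|B_2\Psi\|^2\lesssim\sum_i\big(\|\Lambda^{1/2}E_i\|^2+\nu^{-1}\|e_i\|^2\big)+\nu\|n\|^2\lesssim D.\qedhere
\]
\end{proof}

\section{The long-time limit. Proof of Theorem \ref{thm:C}}\label{sec:scat}
We identify an element of $\K$ with its components $(Z_+,Z_-)$ and call it \emph{tangential} if $\nabla c_\pm\cdot Z_\pm=0$. Let $s\to+\infty$; the limit $s\to-\infty$ is treated in the same way.

\begin{theorem}\label{thm:W}
For every $\Psi\in\H_k$, the limit $W\Psi:=\lim e^{isM}e^{-isT}\Psi$ exists in $\K$ and is tangential. The range of the isometry $W$ contains every tangential pair $(\zeta_+,\zeta_-)$ such that $\zeta_\pm=0$ on $\{\nabla c_\pm=0\}$.
\end{theorem}

Theorem \ref{thm:C} is a direct consequence.

\begin{proof}[Proof of Theorem \ref{thm:C}]
We apply Theorem \ref{thm:W} to each mode, with $s=kt$. Since the norm of each mode is conserved, we may sum over $k$ by dominated convergence. This proves all the statements except the one on $\nabla p$.

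The operator $G$ is compact and vanishes on $\H_k^0$. On the orthogonal complement of $\H_k^0$, $e^{-isT}\rightharpoonup0$ by Theorem \ref{thm:B}. Hence $\|\nabla_kp_k(t)\|\to0$. Moreover, $\|\nabla_kp_k(t)\|\le C\|\Psi_k(0)\|_\K$ uniformly in $k$, so that we may sum again.
\end{proof}

\subsection{Auxiliary results}
\begin{lemma}\label{lem:comp}
For every continuous function $\psi$, the operator $\psi(T)-\psi(M):\H_k\to\K$ is compact.
\end{lemma}
\begin{proof}
By \eqref{eq:T}, $T-M$ is compact. Hence so is $T^n-M^n=\sum_{j<n}M^j(T-M)T^{n-1-j}$. We conclude by polynomial approximation.
\end{proof}

\begin{lemma}\label{lem:curl}
The space $\mathcal D:=\{(Y,V)\in\H_k:\curl Y,\curl V\in L^2(\Omega)\}$ is dense in $\H_k$, and invariant under $\psi(T)$ for $\psi\in C_c^\infty(\R)$. If $\Psi\in\mathcal D$, then $e^{-isT}\Psi\in\mathcal D$, and its curls are $O(1+|s|)$ in $L^2(\Omega)$.
\end{lemma}
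\begin{proof}
The $L^2$-projection of a smooth field $X$ onto $\mathcal S_k$ has the form $X-\nabla_k\phi$, so it has the same curl as $X$. This proves the density.

Along $e^{-isT}\Psi$, \eqref{eq:T} reads
\begin{equation}\label{eq:evol}
\partial_sZ_\pm=-ic_\pm Z_\pm-i\rho^{-1}\nabla_kq .
\end{equation}
Thus $\omega_\pm:=\curl(\rho Z_\pm)$ satisfies, in $H^{-1}(\Omega)$,
\[
\partial_s(e^{isc_\pm}\omega_\pm)=-ie^{isc_\pm}\rho\,\nabla^\perp c_\pm\cdot Z_\pm .
\]
The right-hand side is bounded in $L^2$, so $\|\omega_\pm(s)\|=O(1+|s|)$. The fields $Y,V$ are combinations of $\rho Z_\pm$ with $C^1$ coefficients, and their curls obey the same bound. Finally, $\psi(T)$ is an integral of $e^{-isT}$ against a Schwartz function.
\end{proof}

\subsection{Proof of Theorem \ref{thm:W}}
On $\H_k^0$ the limit is the identity, and the elements of $\H_k^0$ are tangential. By Theorem \ref{thm:B}, the orthogonal complement of $\H_k^0$ is $\Ran\one_{\R\setminus\mathcal C}(T)$. The operators $e^{isM}e^{-isT}$ are isometries. By density, linearity and symmetry, it is therefore enough to prove the existence of a tangential limit for
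\[
\Psi=\psi(T)\Psi_0,\qquad\Psi_0\in\mathcal D,\quad\psi\in C_c^\infty(\operatorname{int}J),
\]
with $J$ as in Section \ref{sec:refined}. Let $Y(s)$, $Z_\pm(s)$ and $q(s)$ be associated with $\Psi(s)=e^{-isT}\Psi$, and set $X(s):=e^{isc}Z_+(s)$.

\textbf{Localization.} Let $\tilde\psi\in C_c^\infty(\operatorname{int}J)$ equal $1$ on $\supp\psi$. Since $\Psi(s)\rightharpoonup0$, Lemma \ref{lem:comp} gives $\Psi(s)-\tilde\psi(M)\Psi(s)\to0$. As $c_-<0$, we obtain
\begin{equation}\label{eq:loc}
Z_-(s)\to0\ \text{ in }L^2(\Omega),\qquad Z_+(s)\to0\ \text{ in }L^2(\Omega\setminus\Sigma_J).
\end{equation}

\textbf{Convergence of the tangential part.} By \eqref{eq:evol},
\[
X(s_2)-X(s_1)=-i\rho^{-1}\int_{s_1}^{s_2}e^{isc}\,\nabla_kq(s)\,ds .
\]
On $\Sigma_J$, the components of $\nabla_kq$ along $e_z$ and $\nabla^\perp c$ are sums over the charts of bounded, $s$-independent multiples of $\varphi q$ and $\partial_y(\varphi q)$. It thus suffices to estimate
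\[
R:=\int_{s_1}^{s_2}e^{is\sigma}\Lambda(\varphi q)(s)\,ds\quad\text{in }L^2(\R^2).
\]
Let $H(\tau,\sigma,\eta):=\int_{s_1}^{s_2}e^{is\tau}\widehat{\varphi q}(s,\sigma,\eta)\,ds$, so that $\hat R(\sigma,\eta)=\langle\eta\rangle H(\sigma,\sigma,\eta)$. For fixed $\tau$ and $\eta$,
\[
|H(\tau,\tau,\eta)|^2\le\sup_\sigma|H(\tau,\sigma,\eta)|^2\le\langle\eta\rangle\|H(\tau,\cdot,\eta)\|^2+\langle\eta\rangle^{-1}\|\partial_\sigma H(\tau,\cdot,\eta)\|^2 .
\]
We multiply by $\langle\eta\rangle^2$, integrate, and use Plancherel's identity in $\tau$:
\[
\|R\|^2\le2\pi\int_{s_1}^{s_2}\|B_1\Psi(s)\|^2ds .
\]
By Corollary \ref{cor:smooth}, the part of $X(s)$ orthogonal to $\nabla c$ converges in $L^2(\Sigma_J)$.

\textbf{Decay of the normal part.} The energy is conserved. By \eqref{eq:loc} and the previous step, the energy carried by the component of $Z_+(s)$ along $\nabla c$ in $\Sigma_J$ therefore has a limit. Let us show that this limit is zero.

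The field $\varphi Y_\perp(s)$ has compact support. Its divergence is bounded in $L^2$, and its curl is $O(1+s)$ by Lemma \ref{lem:curl}. Hence $\|n(s)\|_{H^1}=O(1+s)$, while $\|n(s)\|=O(1)$. It follows that
\[
\|n(s)\|^4\le\|\Lambda^{-1/2}n(s)\|^2\,\|n(s)\|\,\|\Lambda n(s)\|\le C_\Psi(1+s)\|B_2\Psi(s)\|^2 .
\]
We sum over the charts and use Corollary \ref{cor:smooth}:
\[
\int_0^\infty\|\nabla c\cdot Y(s)\|^4_{L^2(\Sigma_J)}\frac{ds}{1+s}<\infty .
\]
So $\nabla c\cdot Y(s)\to0$ in $L^2(\Sigma_J)$ along a sequence $s\to\infty$. By \eqref{eq:loc}, the same holds for $\nabla c\cdot Z_+=\nabla c\cdot(Z_--2vY)$. The limit of the normal energy is thus zero. We have proved that $W\Psi$ exists and is tangential.

\textbf{The range of $W$.} This range is closed, and $c^{-1}(\mathcal C)\cap\{\nabla c\ne0\}$ has zero area. By density and symmetry, it suffices to consider
\[
\zeta=(2vc^{-1}\Theta,\,0),\qquad\Theta=\theta_1\nabla^\perp c+\theta_2e_z,\qquad\theta_1,\theta_2\in C_c^\infty\big(c^{-1}(\operatorname{int}J)\big).
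\]
Note that $\dv_k\Theta=\nabla\theta_1\cdot\nabla^\perp c+ik\theta_2$ is of class $C^1$. For any $\Psi\in\Ran\one_J(T)$, \eqref{eq:evol} and $\nabla c\cdot\Theta=0$ give
\[
\frac d{ds}\big(e^{isM}\Psi(s),\zeta\big)_\K=-i\int_\Omega e^{isc}\nabla_kq\cdot\overline\Theta=i\int_\Omega e^{isc}q\,\overline{\dv_k\Theta}=O\big(s^{-1}\|q(s)\|_{H^1}\big).
\]
In the last step we integrated by parts along $\nabla c/|\nabla c|^2$. We integrate from $s$ to $\infty$ and use Corollary \ref{cor:smooth}. With $\zeta_s:=e^{-isM}\zeta$, this yields
\[
\big|(W\Psi,\zeta)_\K-(\Psi,e^{isT}\P\zeta_s)_\K\big|\le C_\zeta\,s^{-1/2}\|\Psi\|_\K .
\]
Taking the supremum over $\Psi$, we find $\|\one_J(T)W^*\zeta\|_\K=\lim\|\one_J(T)\P\zeta_s\|_\K$.

Both components $Y,V$ of $\zeta_s$ have the form $e^{-isc}\Theta'$, where $\Theta'$ is $C^1$, is supported in $\supp\Theta$, and satisfies $\nabla c\cdot\Theta'=0$. By the Riemann--Lebesgue lemma, $\zeta_s\rightharpoonup0$ and
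\[
\dv_k(e^{-isc}\Theta')=e^{-isc}\dv_k\Theta'\rightharpoonup0\quad\text{in }L^2(\Omega).
\]
The latter convergence is strong in $(H^1(\Omega))'$, hence $\P\zeta_s-\zeta_s\to0$.

Choose a continuous $\psi$ with $0\le\psi\le\one_J$ and $\psi=1$ on $c(\supp\Theta)$. By Lemma \ref{lem:comp},
\[
\psi(T)\P\zeta_s=\psi(M)\zeta_s+o(1)=\zeta_s+o(1).
\]
Therefore $\|W^*\zeta\|_\K\ge\|\zeta\|_\K$. Since $WW^*$ is the orthogonal projector onto $\Ran W$, we conclude that $\zeta\in\Ran W$. \qed

\section{Less regular profiles. Proof of Proposition \ref{prop:sharp}}\label{sec:sharp}
We construct a weakly damped oscillation of a thin flux tube of radius $\varepsilon\to0$. Let $k=1$, $\beta:=1+\theta\in(1,2)$ and $d:=\varepsilon^{2/\beta}<\varepsilon$. Hidden constants are independent of $\varepsilon$.

\textbf{The profile.} Fix a smooth function $S:\R\to[0,1]$ that vanishes near $(-\infty,0]$ and equals $1$ near $[1,\infty)$. With $\delta\asymp\varepsilon^2=d^\beta$ to be chosen below, set $b^2:=1+\alpha$, where
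\[
\alpha:=-\delta\Big(1-S\Big(\frac{|x|-\varepsilon}d\Big)\Big)+S\Big(\frac{|x|-\varepsilon}d\Big)(|x|-\varepsilon)_+^\beta .
\]
These profiles are smooth and radial. Rescaling $|x|-\varepsilon$ by $d$ shows that they are bounded in $C^{1,\theta}$.

\textbf{The outer solution.} In $O_\varepsilon:=\{\varepsilon+d<|x|<1\}$ we have $\alpha=(|x|-\varepsilon)^\beta$, whatever $\delta$ is. Let $q$ minimize $\int_{O_\varepsilon}\alpha^{-1}|\nabla_1q|^2$ under the constraint $q=1$ on $\{|x|=\varepsilon+d\}$, and let $\mathcal E$ be the minimum. The minimizer is real and radial, and we extend it by $1$ inside. Comparison with the constant $1$ gives $\mathcal E\lesssim1+\varepsilon d^{1-\beta}\lesssim1$. Moreover, for $x\in O_\varepsilon$,
\[
|q(x)-1|^2\le\mathcal E\int_{\varepsilon+d}^{|x|}\frac{\alpha(t)}{2\pi t}\,dt\lesssim|x|^\beta .
\]
Hence $q\ge1/2$ on a fixed disc, so that $\|q\|\gtrsim1$ and $\mathcal E\asymp1$. We choose $\delta:=\pi\varepsilon^2/\mathcal E$.

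\textbf{The quasimode.} Define
\[
Y:=\frac{\nabla_1q}\alpha\ \text{ in }O_\varepsilon,\qquad Y:=\Big(-\frac{\mathcal Ex}{2\pi|x|^2},0\Big)\ \text{ for }\varepsilon<|x|<\varepsilon+d,\qquad Y:=-\frac1\delta\Big(\frac x2,i\Big)\ \text{ for }|x|<\varepsilon .
\]
In each region $\dv_1Y=0$. The flux of $Y_\perp$ equals $-\mathcal E$ on both sides of the two interfaces, and vanishes on the wall. Thus $Y\in\mathcal S_1$.

The residual $f:=\alpha Y-\nabla_1q$ vanishes in $O_\varepsilon$, is bounded in the thin annulus, and equals $(x/2,0)$ in the inner disc. Since $\alpha\ge\varepsilon^2$ in $O_\varepsilon$, we obtain
\[
\|f\|^2\lesssim\varepsilon d,\qquad\|Y\|^2\lesssim\varepsilon^{-2}.
\]
For $\Psi:=(Y,-Y)$, \eqref{eq:T} gives $(T-1)\Psi=(0,\,-f+\nabla_1(G\Psi-q))$. The second component belongs to $\mathcal S_1$, so it is orthogonal to $\nabla_1(G\Psi-q)$. Therefore $\|(T-1)\Psi\|_\K\le\|f\|$ and $\|G\Psi-q\|\le\|f\|$. In particular, $\|G\Psi\|\gtrsim1$.

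\textbf{Conclusion.} Assume that \eqref{eq:A} holds with a constant $C$. For $\nu>0$,
\[
\Psi=i\int_0^\infty e^{is(1+i\nu)}e^{-isT}(T-1-i\nu)\Psi\,ds .
\]
We apply $G$ and use the Cauchy--Schwarz inequality, which gives $\|G\Psi\|^2\lesssim C(\nu\|Y\|^2+\nu^{-1}\|f\|^2)$. For $\nu=\|f\|/\|Y\|$ this reads
\[
1\lesssim C\|f\|\|Y\|\lesssim C\varepsilon^{1/\beta-1/2}.
\]
Since $\beta<2$, necessarily $C\to\infty$ as $\varepsilon\to0$. \qed

\appendix
\section{Derivation of the first-order system. Proof of Lemma \ref{lem:wp}}\label{app}
\textbf{The change of unknowns.} The relations \eqref{eq:YV} are triangular: they determine first $Y_\perp$, next $Y_3$, and then $V$. On functions with zero average in $z$, they define an isomorphism of $L^2(Q)^6$. They also give $\dv h=b\dv Y$ and $\dv u=\dv V+U\dv Y$, and the same relations hold for the normal components on the wall. Hence the constraints on $(u,h)$ amount to $\Psi_k\in\H_k$ for all $k\ne0$.

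Set $\xi:=\partial_z^{-1}Y$ and $\mathcal LX:=b\,\partial_zX-(X\cdot\nabla b)e_z$. The operator $\mathcal L$ is injective on fields with zero average. Substituting \eqref{eq:YV}, we find that the second equation of \eqref{eq:mhd} reads $\mathcal L(\partial_t\xi-V)=0$, that is, $V=\partial_t\xi$. The first equation then becomes
\[
\rho(\partial_t+U\partial_z)^2\xi-b^2\partial_z^2\xi+\nabla p=0 .
\]
Since $U^2-v^2=c_+c_-$, the system \eqref{eq:mhd} is equivalent to
\begin{equation}\label{eq:first}
\partial_t\Psi_k+ikM\Psi_k+(0,\rho^{-1}\nabla_kp_k)=0,\qquad\Psi_k\in\H_k .
\end{equation}

\textbf{The operators $T$ and $G$.} The operator $T$ is the compression of a bounded self-adjoint operator, so it is bounded and self-adjoint. For $\Psi\in\H_k$, the first component $-V$ of $M\Psi$ already belongs to $\mathcal S_k$. The orthogonal complement of $\mathcal S_k$ in $L^2(\rho\,dx)^3$ is $\rho^{-1}\nabla_kH^1(\Omega)$. This gives \eqref{eq:T}, where $q\in H^1(\Omega)$ is determined by
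\[
2UV+c_+c_-Y+\rho^{-1}\nabla_kq\in\mathcal S_k .
\]
For $X\in\mathcal S_k$ and $m\in C^1(\overline\Omega)$, testing with $m\phi$ shows that $\int mX\cdot\overline{\nabla_k\phi}=-\int(\nabla m\cdot X)\overline\phi$. In addition,
\[
2\nabla U\cdot V+\nabla(c_+c_-)\cdot Y=\nabla c_+\cdot Z_++\nabla c_-\cdot Z_- .
\]
These two identities yield \eqref{eq:q}.

The choice $\phi=q$ gives $|k|\,\|\nabla_kq\|\le C\|\Psi\|_\K$. The operator $G$ is compact because $L^2(\Omega)$ embeds compactly into $(H^1(\Omega))'$. It is bounded into $H^2_{loc}(\Omega)$ by interior elliptic regularity. Finally, projecting \eqref{eq:first} onto $\H_k$ gives $\partial_t\Psi_k=-ikT\Psi_k$, and comparison with \eqref{eq:T} gives $p_k=ikG\Psi_k$. \qed

\end{document}
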